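\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\ef}{\hfill$\blacksquare$\vskip 3mm}
\newcommand{\step}[1]{\smallskip\noindent - #1.}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\z}{\zeta}
\newcommand{\eps}{\epsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\HH}{\mathbb H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Non-uniqueness of two-dimensional Euler flows with bounded vorticity in domains with reentrant corners}
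\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional incompressible Euler equations, without external force, in a bounded domain with corners. Yudovich's uniqueness theorem for bounded vorticity is known to hold when no angle exceeds $\pi/2$, and it has been an open question whether it holds on general polygons. We show that it does not. On every simply connected polygon with at least three angles equal to $3\pi/2$, we construct two different solutions with the same bounded initial vorticity. The proof combines the singularity decomposition of the velocity with estimates for its material derivatives. These allow us to prescribe the singular coefficients at one corner, as functions of time, by choosing the initial vorticity near the other two.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider an ideal incompressible fluid in a bounded Jordan domain $\Om\subset\mathbb R^2=\mathbb C$ whose boundary has corners. Its motion is described by the following system (E) for the velocity $u$ and the vorticity $\om$:
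\begin{align}
&\pa_t\om+u\cdot\na\om=0\quad\hbox{in}\ \Om,\qquad \om|_{t=0}=\om_0,\label{E1}\\
&u=(\pa_2\psi,-\pa_1\psi),\qquad -\Delta\psi=\om,\qquad \psi(t)\in H^1_0(\Om).\label{E2}
\end{align}
Equation \eqref{E1} says that the vorticity is carried by the flow. The Biot--Savart law \eqref{E2} contains the incompressibility and the slip condition on $\pa\Om$. A \emph{Yudovich solution} on $[0,T]$ is a function $\om\in L^\infty((0,T)\times\Om)$ such that, with $u$ given by \eqref{E2},
\begin{equation}\label{weak}
\int_0^T\!\!\int_\Om\om\,(\pa_t\phi+u\cdot\na\phi)+\int_\Om\om_0\,\phi(0,\cdot)=0\qquad\hbox{for all}\ \phi\in C_c^\infty([0,T)\times\Om).
\end{equation}

We first review the classical theory. On smooth domains, Yudovich \cite{Y} proved in 1963 that every $\om_0\in L^\infty$ gives a unique global solution in this class. A Lagrangian proof can be found in Marchioro and Pulvirenti \cite{MP}. For unbounded vorticity, uniqueness can fail: see Vishik \cite{V} for an example with an external force, and Bru\`e, Colombo and Kumar \cite{BCK} for vorticity in $L^p$ with $p$ close to $1$.

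On non-smooth domains, existence is well understood. It was proved by Taylor \cite{Ta} for convex domains, and by G\'erard-Varet and Lacave \cite{GL} for a class containing all bounded simply connected domains. Whether these solutions are unique has remained open, even for polygons. Our main result gives a negative answer.

\begin{thm}\label{main}
Let $\Om$ be a bounded Jordan domain which coincides with a sector of opening $3\pi/2$ near each of three boundary points. Then there exist $\om_0\in L^\infty(\Om)$, $T>0$ and two Yudovich solutions $\om^+,\om^-$ of {\rm (E)} on $[0,T]$ with initial vorticity $\om_0$, which do not coincide on any interval $[0,t]$ with $t>0$.
\end{thm}

\begin{rmk}
The cross made of five unit squares is an example. Both solutions are Lagrangian and conserve the energy, and no vorticity is created at the boundary; see Theorem \ref{precise}. By \cite{GL} they can be continued for all times. The scaling $\om\mapsto\beta\om(\beta t,\cdot)$ makes $\om_0$ arbitrarily small.
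\end{rmk}

\begin{rmk}
The construction uses two singular terms of the velocity at one corner, and an obtuse convex corner has only one. The case of convex polygons is not decided here.
\end{rmk}

We now recall the known uniqueness results on domains with corners. When no angle exceeds $\pi/2$, uniqueness follows from the works of Bardos, Di Plinio and Temam \cite{BDT}, Lacave, Miot and Wang \cite{LMW}, and Di Plinio and Temam \cite{DT}. For larger angles, the results restrict the vorticity. Lacave \cite{L} treated compactly supported vorticity of one sign. Lacave and Zlato\v s \cite{LZ} treated angles less than $\pi$ and vorticity constant near the boundary, and Han and Zlato\v s \cite{HZ} extended this to a class containing all convex domains. Agrawal and Nahmod \cite{AN1} allowed nonnegative vorticity on one side of the bisector of an obtuse corner. In \cite{AN2} they proved uniqueness for all bounded vorticities on certain rough domains without corners, including $C^{1,\alpha}$ domains with $\alpha>1/2$.

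In the negative direction, the closest work is \cite{LZ}, where it is shown that a fluid particle may reach a reentrant corner in finite time. This defeats the usual proof of uniqueness, but it does not produce a second solution. We know of no earlier example of non-uniqueness with bounded vorticity on a bounded Jordan domain.

To see the role of the angle, let $\varrho$ be the distance to a corner of opening $3\pi/2$. The velocity has a singularity decomposition
\begin{equation}\label{dec0}
u=c_1(t)u_1+c_2(t)u_2+u_{\rm reg},\qquad |\na u_1|\sim\varrho^{-4/3},\quad|\na u_2|\sim\varrho^{-2/3},
\end{equation}
where $u_1,u_2$ are fixed and $u_{\rm reg}$ is as regular as in a smooth domain. Very small coefficients $c_1,c_2$ therefore produce a very fast motion near the corner.

We use a singularity decomposition, as do Ming and Wang \cite{MW} for water waves with acute contact angles. They split off the explicit singular parts at a corner, subtract corner values to improve the remainders, and differentiate along the flow, since material derivatives keep regularity which spatial derivatives lose. We likewise use material derivatives to estimate the coefficients in \eqref{dec0}. The proof has three ingredients.

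First, we show that $c_1(t),c_2(t)$ at one corner can be prescribed, up to a negligible error, through the initial data. Let the fluid stream around the other two corners. A particle passing close to one of them turns abruptly, and this leaves a short signal in $c_1,c_2$. Bounded vorticity produces signals of class $C^{5/2}$, and a Calder\'on reproducing formula inverts this relation. Estimates for two material derivatives of the velocity show that all other contributions are small in $C^{5/2}$.

Second, we choose $c_1,c_2$ so that $u_1,u_2$ generate a Smale horseshoe near the first corner. It acts during a sequence of very short time intervals, on scales which increase with time.

Third, we pass a difference between two solutions from each scale to the next. A difference of vorticity at one scale slightly displaces the particles at the next scale. The horseshoe enlarges this displacement, and suitably placed vorticity turns it into a new difference of vorticity. The chain starts from scale zero at time zero. A single fixed point argument produces $\om_0$ and both solutions.

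Finally, we mention other sources of ideas. Time regularity of trajectories of Yudovich flows goes back to Gamblin \cite{Ga}. Lie brackets were used to control fluids by Agrachev and Sarychev \cite{AS}. A cascade from small to large scales underlies Depauw's example \cite{De} for the linear transport equation. In contrast with that example, each of our two velocities has an almost everywhere unique flow, and the non-uniqueness comes from the coupling \eqref{E2}.

\subsection{Organization of the paper}
Section 2 contains the singularity decomposition and the fixed building blocks. Section 3 reformulates the problem as a fixed point problem. In Section 4 we show that the map preserves a convex set. In Section 5 we estimate material derivatives and show that the auxiliary error vanishes at a fixed point. Section 6 completes the proof.

\subsection{Notations}
\noindent - $\z=x+iy$ is a point of the upper half-plane $\HH$. Vectors are identified with complex numbers.\\
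- $X_\#\nu$ is the push-forward of a measure $\nu$. Densities are taken with respect to $dxdy$.\\
- $\ell_k(s)=s\log^k(e^k+1/s)$ for $k=1,2$.\\
- $d_p(\z,\z')=\big||\z-p|(\z-p)-|\z'-p|(\z'-p)\big|$. This distance is comparable to $|\z-\z'|(|\z-p|+|\z'-p|)$.\\
- $f_a(s)=a^{-1}f(s/a)$ for a convolution kernel $f$ on $\mathbb R$.\\
- The construction has one small parameter $\rho_1$, which is chosen last. Constants $C,c$ do not depend on $\rho_1$, and $o(1)$ refers to $\rho_1\to0$. Both are uniform in the index $n$ and over the set $\cK$ of Section 3.

\section{Preliminaries}

Let $\Psi:\HH\to\Om$ be conformal, with the three corners corresponding to real points $p_0=0,p_1,p_2$. Schwarz reflection, applied to a rotation of $(\Psi-\Psi(p_j))^{2/3}$, gives
\[
m:=|\Psi'|^2=|\z-p_j|\,m_j(\z)\qquad\hbox{near}\ p_j,
\]
where $m_j$ is smooth, positive and even in $y$. After a dilation of $\z$ we have $m_0(0)=1$. Put
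\[
d\mu=m\,dxdy,\qquad r(\z)=\min_j|\z-p_j|.
\]
We represent a vorticity $\om$ by the measure $\nu=(\om\circ\Psi)\mu$. By conformal invariance of the Green function, as in \cite{LMW}, the particles obey
\begin{equation}\label{ode}
\dot\z=b/m,\qquad b=\overline{\Psi'}\;u\circ\Psi=\cB\nu,
\end{equation}
where
\begin{equation}\label{BS}
\overline{\cB\nu(\z)}=\frac{i}{2\pi}\int_{\mathbb C}\frac{d\tilde\nu(\z')}{\z'-\z}=\int_\HH K(\z,\z')\,d\nu(\z'),\qquad K=\frac{y'}{\pi(\z-\z')(\z-\bar\z')}.
\end{equation}
Here $\tilde\nu$ is the odd extension of $\nu$ across the real axis. All measures below are supported in a fixed bounded set.

\begin{lem}\label{pot}
(1) If $|\nu|$ has density at most $A$ and is supported in a disc of radius $R$, then $|\cB\nu|\le CAR$ and $|\cB\nu(\z)-\cB\nu(\z')|\le CA\ell_1(|\z-\z'|)$.

(2) If $X_\#|\nu|$ and $X'_\#|\nu|$ have densities at most $A$, and $|X-X'|\le d$, then $|\cB X_\#\nu-\cB X'_\#\nu|\le CA\ell_1(d)$.

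(3) If these densities are at most $A|\z-p|$, and $d_p(X,X')\le d$, then $|\cB X_\#\nu-\cB X'_\#\nu|\le CA\ell_2(d)$.
\end{lem}
\pf Part (1) is classical \cite{MP}. In (2), the points with $|X-\z|\le2d$ contribute at most $CAd$. For the others, the two kernels differ by at most $Cd|X-\z|^{-2}$, which gives the logarithm. For (3), decompose dyadically according to $R=|X-p|+|X'-p|$. The part $R\le\sqrt d$ contributes $CAd$ by (1). Each other shell contributes $CAR\,\ell_1(d/R)\le CA\ell_1(d)$ by (2), and there are $O(\log(e+1/d))$ shells. \ef

The next lemma is the decomposition \eqref{dec0}. For $k=1,2$ and real $p$, let
\[
F_k(\z)=-\pi^{-1}\im\z^{-k},\qquad c_k(\nu,p)=\int F_k(\z-p)\,d\nu(\z),\qquad c_k(\nu)=c_k(\nu,0).
\]

\begin{lem}\label{decomp} (Singularity decomposition)
If $|\nu|$ has density at most $A|\z-p|$, then $|c_k(\nu,p)|\le CA$ and
\[
\cB\nu=c_1(\nu,p)+c_2(\nu,p)(\bar\z-p)+b_{\rm reg},
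\]
where $b_{\rm reg}(p)=0$ and $|b_{\rm reg}(\z)-b_{\rm reg}(\z')|\le CAR\,\ell_1(|\z-\z'|)$ for $|\z-p|,|\z'-p|\le R$.
\end{lem}
\pf Take $p=0$ and insert in \eqref{BS} the identity
\[
\frac1{\z'-\z}=\frac1{\z'}+\frac{\z}{\z'^2}+\frac{\z^2}{\z'^2(\z'-\z)}.
\]
The first two terms are integrable and give $c_1,c_2$. The part of $\nu$ in $|\z'|\le2R$ has density at most $2AR$, and its coefficient $c_2$ is $O(AR)$. Hence Lemma \ref{pot}(1) gives the bound for this part. For the other part, the derivative of the remainder on $|\z|\le R$ is at most $CAR\int_{|\z'|>2R}|\z'|^{-2}\le CAR\log(e+1/R)$. \ef

Let $\xi$ solve $\xi'=(1+\xi^2)^{-1/2}$, $\xi(0)=0$. The trajectory of the field $1/|\z|$ through $ih$ at time $s$ is $h\,\xi((t-s)/h^2)+ih$. The function $\kappa=\xi''=-\xi(1+\xi^2)^{-2}$ is odd and is $O(|s|^{-3/2})$ at infinity.

\begin{lem}\label{calderon} (Reproducing formula)
There are an odd $\varphi\in C_c^\infty(\mathbb R)$ and a smooth function $P$, bounded with all its derivatives, such that
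\[
\int_0^H(\kappa*\varphi)_{h^2}*f\,\frac{dh}h=f-P_{H^2}*f\qquad\hbox{for}\ f\in C^1_c(\mathbb R),\ H>0.
\]
\end{lem}
\pf For odd $\varphi$, the function $q=\kappa*\varphi$ is even and has integral zero. So $P(s)=\frac1{2s}\int_0^sq$ is integrable and has bounded derivatives of all orders. Moreover $-h\pa_hP_{h^2}=q_{h^2}$, and the formula follows if $\int P=1$. The Fourier transform of this identity gives $\int P=\frac12\int_0^\infty\hat\kappa\hat\varphi\,d\tau/\tau$. Since $\hat\kappa\not\equiv0$, this is nonzero for $\varphi=\phi'$ with a suitable even $\phi\in C_c^\infty$. We normalize $\varphi$ accordingly. \ef

Next we construct the horseshoe. Fix $\theta=10^{-9}$ and $\Lambda=2+30\theta$. In a plane with coordinate $w=w_1+iw_2$, let
\[
R^k_\pm=\{|w_1\mp\tfrac12|\le\tfrac12-k\theta,\ |w_2|\le1-k\theta\},\qquad S_\pm(w)=\big(\Lambda(w_1\mp\tfrac12),\ \Lambda^{-1}w_2\pm\tfrac12\big).
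\]

\begin{prop}\label{horseshoe}
There are $\iota\in(0,10^{-3})$ and real $g_1,g_2\in C_c^\infty(0,1)$ with the following property. Let $w(\z)=e^{-i\pi/6}(\z-i)/\iota$. The solutions of
\begin{equation}\label{model}
\dot\z=\big(g_1(t)+g_2(t)\bar\z\big)/|\z|
\end{equation}
starting from $w\in R^1_\pm$ stay in $|\z-i|\le1/4$. In the coordinate $w$, the time-one map $\Phi$ satisfies $|\Phi-S_\pm|+|D\Phi-DS_\pm|\le\theta$ on $R^1_\pm$.
\end{prop}
\pf For a function $G$, set $V_G=|\z|^{-1}(\pa_yG,-\pa_xG)$ and $\{G,G'\}=V_GG'$, so that $[V_G,V_{G'}]=V_{\{G,G'\}}$. The fields in \eqref{model} are $V_y$ and $V_{xy}$. The Lie algebra $\mathfrak g$ generated by $1,y,xy$ contains
\begin{gather*}
G_3=\{y,xy\}=\frac y{|\z|},\qquad G_4=-\{y,G_3\}=\frac{xy}{|\z|^4},\\
G_5=-\tfrac12\{xy,G_3\}=\frac{x^2y}{|\z|^4},\qquad G_6=\{y,G_4\}=\frac y{|\z|^5}-\frac{4x^2y}{|\z|^7}.
\end{gather*}
Write $y=1+s$ and $O_d=O(|\z-i|^d)$. Then $xy=x+xs$ and
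\begin{gather*}
G_4=x-3xs+O_3,\qquad G_5=x^2+O_3,\\
G_6=1-4s+10s^2-\tfrac{13}2x^2+O_3,\qquad 2G_3+G_5=2-x^2s+O_4.
\end{gather*}
Let $\mathfrak g_d$ be the space of homogeneous polynomials of degree $d$ in $(x,s)$ which agree with an element of $\mathfrak g$ up to $O_{d+1}$. The flat Poisson bracket maps $\mathfrak g_d\times\mathfrak g_{d'}$ to $\mathfrak g_{d+d'-2}$. The expansions show that $\mathfrak g_1,\mathfrak g_2$ contain all polynomials of their degree, and that $\mathfrak g_3\neq0$. The algebra $\mathfrak g_2\cong\mathfrak{sl}_2$ acts irreducibly on each degree, and the flat bracket of $x^3$ and $s^d$ is nonzero. By induction, every $\mathfrak g_d$ contains all homogeneous polynomials of degree $d$.

Multiply the element of $\mathfrak g$ representing a polynomial of degree $d$ by $\iota^{2-d}$. We see that, in the coordinate $w$, every polynomial Hamiltonian field is a $C^2_{\rm loc}$ limit as $\iota\to0$ of fields $V_G$ with $G\in\mathfrak g$.

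Take a smooth $\chi$ with $\chi(s)=\pm1$ for $\pm s\ge\theta$. On $R^1_\pm$, the map $S_\pm$ is obtained by applying in turn
\[
w\mapsto(\Lambda w_1,w_2/\Lambda),\qquad w\mapsto(w_1,w_2+\tfrac12\chi(w_1)),\qquad w\mapsto(w_1-\tfrac\Lambda2\chi(w_2),w_2).
\]
These are flows of smooth Hamiltonians, independent of the sign. Approximate the Hamiltonians by polynomials in $C^3$ on a large disc, and then fix $\iota$ small. Thus $S_\pm$ is approximated in $C^1$ by a composition of three flows of fields $V_G$, $G\in\mathfrak g$.

Finally we use the classical product formulas (see \cite{CHMM})
\[
(e^{V/N}e^{V'/N})^N\to e^{V+V'},\qquad (e^{-V'/\sqrt N}e^{-V/\sqrt N}e^{V'/\sqrt N}e^{V/\sqrt N})^N\to e^{[V,V']}.
\]
The broken trajectories converge uniformly on compact sets, and the same formulas for the tangent lifts give $C^1$ convergence. Hence each of the three flows is approximated by a finite composition of flows of $\pm V_y,\pm V_{xy}$. Such a composition is the time-one map of \eqref{model} for suitable $g_1,g_2$. \ef

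We also need a background flow. Regard $F=(F_1,F_2)$ as a harmonic function on $\Om$. For $\om\in C_c^\infty(\Om)$ with velocity $u$, let $\dot u$ be the velocity of the vorticity $-u\cdot\na\om$, and put
\[
I_1[\om]=\int(u\cdot\na F)\,\om,\qquad I_2[\om]=\int\big(\dot u\cdot\na F+u\cdot\na(u\cdot\na F)\big)\,\om.
\]
These are the first two formal time derivatives of $(c_1,c_2)$ at $p_0$.

\begin{prop}\label{background}
There is $\om_*\in C_c^\infty(\Om)$ with $I_1[\om_*]=I_2[\om_*]=0$ whose measure $\nu_*$ satisfies
\begin{equation}\label{linear}
c_1(\nu_*)=c_2(\nu_*)=0,\qquad c_1(\nu_*,p_j)=m_j(p_j),\quad c_2(\nu_*,p_j)=0\quad(j=1,2).
\end{equation}
\end{prop}
\pf The six harmonic functions $F_k(\cdot-p_j)$ are linearly independent, so some $\om^0\in C_c^\infty(\Om)$ satisfies \eqref{linear}. We correct $\om^0$ by curls of divergence-free fields supported in small discs. Such a field is the velocity of its own curl, and the correction preserves \eqref{linear}.

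\step{Choice of profiles}
Consider smooth divergence-free fields $v(z)$, supported in the unit disc, with $v(-z)=-v(z)$. Let $Q_\alpha[v]$ be the expression $I_\alpha$ computed in the whole plane with $z^2$ in place of $F$. Since $\curl v=-2i\pa_zv$, integration by parts gives, with complex products,
\[
Q_1[v]=2i\int v^2,\qquad Q_2[v]=4i\int v\,\dot v.
\]
For $v^\phi(z)=e^{i\phi}v(e^{-i\phi}z)$ and $\beta\in\mathbb R$ we have $Q_\alpha[\beta v^\phi]=\beta^{\alpha+1}e^{2i\phi}Q_\alpha[v]$.

Choose $v$ supported in $|z|<1/2$ with $Q_1[v]\ne0$. Let $V=iz\chi(|z|)$, where $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[3/4,\infty)$. The formal time derivative of $v+\beta V$ is $\dot v+\beta\pa_\phi v^\phi|_{\phi=0}$. So the coefficient of $\beta$ in $Q_2[v+\beta V]$ is $2iQ_1[v]+4i\int V\dot v$. Write $\dot v=-2i\pa_{\bar z}\dot\psi$. For $|z|\ge1/2$, the second angular mode of $\dot\psi$ is $\re(Q_1[v]z^{-2})/4\pi$. Hence
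\[
\int V\dot v=-\int\chi'(|z|)\frac{z^2}{|z|}\dot\psi=\frac14Q_1[v].
\]
The coefficient equals $3iQ_1[v]$, so $Q_2\not\equiv0$. Since $v^{\phi+\pi}=v^\phi$, rotation and multiplication give, for $\alpha=1,2$, continuous families $v_{\alpha,Z}$ ($Z\in\mathbb C$) with $Q_\alpha[v_{\alpha,Z}]=Z$.

\step{Concentration of a profile}
Let $\om\in C_c^\infty(\Om)$ have velocity $u$, and let $z_0\in\Om\setminus\supp\om$. For $0<A\le1$ and small $s$, set $v_s=As^{-1}v((z-z_0)/s)$ and $\om_s=\curl v_s$. Write $F_k=\re\mathcal F_k$ with $\mathcal F_k$ holomorphic on $\Om$, and put $\cL Z=\frac12(\re(\mathcal F_k''(z_0)Z))_{k=1,2}$. We claim that
\begin{equation}\label{conc}
\begin{split}
I_1[\om+\om_s]&=I_1[\om]+A^2\cL Q_1[v]+O(s),\\
I_2[\om+\om_s]&=I_2[\om]+A^3s^{-2}\cL Q_2[v]+O(A+A^2/s).
\end{split}
\end{equation}
The whole-plane self-interaction of $v_s$ gives the main terms by Taylor expansion of $F$, because the linear term drops out by parity. The only other new term in $I_1$ is $\int(u\cdot\na F)\om_s=O(s)$.

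For $I_2$, let $\Pi=u\otimes v_s+v_s\otimes u+v_s\otimes v_s$, so that $\|\Pi\|_{L^1}=O(A)$. The change of $\dot u$ is $O(A)$ on $\supp\om$. Near $z_0$ it is $-\mathbb P\operatorname{div}\Pi+O(A)$, where $\mathbb P$ is the Leray projection of the plane. The field $u\cdot\na v_s-v_s\cdot\na u$ is divergence-free, so
\[
(1-\mathbb P)(u\cdot\na v_s+v_s\cdot\na u)=2(1-\mathbb P)(v_s\cdot\na u).
\]
Thus, in the factor multiplying $\om_s$, the terms linear in $v_s$ are $O(A)$ in $L^2$, and the terms free of $v_s$ are bounded. Since $\|\om_s\|_{L^2}=O(A/s)$ and $\|\om_s\|_{L^1}=O(A)$, we obtain \eqref{conc}.

\step{Solving the equations}
The quotient $\mathcal F_2''/\mathcal F_1''$ is not constant, because no combination $\mathcal F_2-c\mathcal F_1$ is bounded. So there are two points outside $\supp\om^0$ at which the corresponding maps $\cL_1,\cL_2$ are invertible. At the first we insert $v_{1,Z_1}$ with $A=1$, $s=s_1$. At the second we insert $v_{2,Z_2}$ with $A=s_2^{2/3}$, $s=s_2$. Then
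\[
I_1=I_1[\om^0]+\cL_1Z_1+O(s_1)+O(s_2),\qquad I_2=J(Z_1)+\cL_2Z_2+O(s_2^{1/3}),
\]
where $J$ is continuous and independent of $s_2,Z_2$. Choose, in this order, a large disc for $Z_1$, a small $s_1$, a large disc for $Z_2$, and a small $s_2$. The map $(Z_\alpha)\mapsto(Z_\alpha-\cL_\alpha^{-1}I_\alpha)$ sends the product of the discs to itself. Brouwer's theorem gives $I_1=I_2=0$. \ef

\section{Reformulation of the problem}

Let $D_*\subset\HH$ be a compact neighborhood of $\supp\nu_*$, and let $D_j=\{\z\in\overline\HH:|\z-p_j|\le r_0\}$. We fix $r_0,c_0>0$ so small that these four sets are disjoint, $m_j$ is smooth and positive on $D_j$, and $\re\cB\nu_*\ge2c_0$ on $D_1\cup D_2$. On $D=D_*\cup D_0\cup D_1\cup D_2$ we have $m\simeq r$.

\subsection{The scales and the convex set}

Let $\eta=10^{-3}$ and $\Lambda_1=\Lambda+3\theta$. For $n\ge1$ define
\begin{gather*}
\rho_{n+1}=\rho_n^{1+\eta},\qquad L_n=\log(1/\rho_n),\qquad t_n=\rho_n^{1/10},\qquad\tau_n=\rho_n^{1/5},\\
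\eps_n=\rho_n^{8-\eta},\qquad\sigma_n=\frac{\rho_{n+1}^{10+\eta^2}}{\pi\rho_n^2},\qquad d_n=\frac{t_n\sigma_n}{\iota\rho_n^2},\qquad U_n=\Big\{|\z-i\rho_n|\le\frac{\rho_n}{100}\Big\}.
\end{gather*}
Let $N_n$ be the largest integer with $2d_n\Lambda_1^{N_n}\le\theta$. Put $s_n=t_n-N_n\tau_n$ and $T=s_0=t_1$.

We have $\rho_n^{8+11\eta}\le\sigma_n\le\rho_{n+1}^8$ and $\rho_n^7\le d_n\le\rho_n^6$. Hence $N_n\le11L_n$, $s_n=(1-o(1))t_n$, and $(\Lambda_1/2)^{2N_n}\le\rho_n^{-363\theta}$. It follows that
\begin{equation}\label{scales}
L_n^2t_n^{1/2}\eps_n=o(\sigma_n),\qquad\tau_n\eps_n\rho_n^{-2}=o(d_n),\qquad(2^{N_n}d_n)^2\ge c\rho_n^{\eta^2/2}.
\end{equation}

The horseshoe will act $N_n$ times, at scale $\rho_n$, during $[s_n,t_n]$. Extend $g_1,g_2$ with period one, and define the desired coefficients by
\[
\gamma_k(t)=\rho_n^{3-k}\tau_n^{-1}g_k\big((t-s_n)/\tau_n\big)\quad\hbox{on}\ [s_n,t_n],\qquad\gamma_k=0\quad\hbox{elsewhere}.
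\]
Then $\gamma_k\in C^3[0,T]$, and $|\gamma_k^{(\alpha)}|\le CT^{8-2\alpha}$ for $\alpha\le3$. On $C^{5/2}[0,T]$ we use the norm
\[
\|f\|_T=\sum_{\alpha\le2}T^{\alpha-5/2}\|f^{(\alpha)}\|_{L^\infty}+[f'']_{C^{1/2}}.
\]

For large constants $M,M'$, fixed in Section 4.3, let $\cK$ be the set of triples $(b^+,b^-,\Sigma)$ with $b^\pm\in C([0,T]\times D;\mathbb C)$ and $\Sigma=(\Sigma_1,\Sigma_2):[0,T]\to\mathbb R^2$, such that $\|\Sigma\|_T\le1$ and the following hold for all $n$.

\smallskip\noindent(K1) The fields $b^\pm$ are divergence-free and real on the real axis, $|b^\pm|\le M$, and
\[
|b^\pm(t,\z)-b^\pm(t',\z')|\le M\ell_1(|\z-\z'|)+M'\ell_2(|t-t'|).
\]
(K2) $\re b^\pm\ge c_0$ on $D_1\cup D_2$.

\smallskip\noindent(K3) For $t\le t_n$, $\rho_n^2\le R\le r_0$ and $|\z|,|\z'|\le R$, the field $f=b^+-\gamma_1-\gamma_2\bar\z$ satisfies
\[
|f(t,\z)|\le MR\,\ell_1(R),\qquad|f(t,\z)-f(t,\z')|\le MR\,\ell_1(|\z-\z'|).
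\]
(K4) $|b^+-b^-|\le\eps_n$ on $[0,t_n]\times D$.

\smallskip\noindent(K5) $\displaystyle\int_0^{s_n}\sup_{U_n}|b^+-b^--\sigma_n|\,dt\le\frac{t_n\sigma_n}{10}$.

\smallskip
The set $\cK$ is convex, and it is compact for uniform convergence of $b^\pm$ and $C^2$ convergence of $\Sigma$. It is not empty: take $\Sigma=0$ and
\[
b^+=\cB\nu_*+{\bf 1}_{D_0}(\gamma_1+\gamma_2\bar\z),\qquad b^-=b^+-\sigma(t){\bf 1}_{D_0},
\]
where $\sigma=\sigma_n$ on $[t_{n+1},s_n]$, $\sigma=\sigma_1$ on $[s_1,T]$, and $\sigma$ is interpolated linearly in the gaps.

\begin{lem}\label{flow}
Let $b$ satisfy {\rm(K1)}. For almost every $a$ in $\supp\nu_*\cup\{r\le r_0/2\}$, the solution $X(t,a)$ of $\dot X=b/m$, $X(0)=a$, is unique and stays in $D\cap\HH$ up to time $T$. Each such trajectory depends continuously on $a$ and on $b$ in the uniform norm. The map $X(t,\cdot)$ is injective and preserves $\mu$. In $D_j$ one has
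\begin{equation}\label{lip}
d_{p_j}(X(t),X(t'))\le CM|t-t'|.
\end{equation}
\end{lem}
\pf The bound \eqref{lip} follows from $|\dot X|\le CM/r$. Since $T$ is small, a trajectory can leave $D\cap\HH$ only through the real axis. Until then the field is locally log-Lipschitz, which gives uniqueness, injectivity and continuous dependence. It preserves $\mu$ because $\operatorname{div}b=0$. As $|\im b|\le M\ell_1(y)$, the axis can be reached only if $\int dt/m(X)=\infty$. But the $\mu$-integral of this quantity over the initial points is at most $T|D|$. \ef

\subsection{The vorticity and the map $\cT$}

Fix an element of $\cK$, and let $X^\pm$ be the flows of $b^\pm/m$. We define one initial measure
\begin{equation}\label{nu}
\nu=\nu_*+\lambda_1+\lambda_2+\sum_{n\ge1}\nu_n.
\end{equation}

\step{The parts $\lambda_j$}
Let $H=\Gamma T^{1/2}$, where $\Gamma\ge1$ is fixed in Section 5.3. Extend $\Sigma_j$ to a function supported in $[-T,2T]$, by rescaling a fixed linear extension operator bounded in $C^2$ and in $C^{5/2}$. Put
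\[
W_j(s,h)=h^{-1}(\varphi_{h^2}*\Sigma_j'')(s),\qquad 0<h\le H.
\]
This function vanishes unless $|s|\le CH^2$. Since $\int\varphi=0$, we have $|W_j|\le C$ and $\int W_j\,ds=0$.

Extend $b^+$ to be constant in time for $t\le0$ and for $t\ge T$. Let $Y(t;s,h)$ be the trajectory of $b^+/m$ through $p_j+ih$ at time $s$. For $|t|\le CH^2$ it stays in $r\le CH$. It stays off the real axis, since (K2) gives $\int dt/m\le c_0^{-1}\int dx<\infty$. Define
\[
\lambda_j=Y(0;\cdot)_\#(W_j\,dsdh).
\]
Each trajectory crosses the line $x=p_j$ at most once, and the flux of $\mu$ through this line is $\re b^+\,dsdh$. Hence $|\lambda_j|\le Cc_0^{-1}\mu$, with $C$ independent of $M,M',\Gamma$.

\step{The parts $\nu_n$}
Fix a continuous $\vartheta$ with $0\le\vartheta\le1$, equal to $1$ on $R^3_+\cup R^3_-$ and supported in $R^2_+\cup R^2_-$. Put
\[
\Theta_n(a)={\bf 1}_{U_n}(a)\prod_{j=0}^{N_n}\vartheta\Big(w\big(X^+(s_n+j\tau_n,a)/\rho_n\big)\Big),\qquad\nu_n=-a_n\Theta_n\,\mu.
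\]
Thus $\nu_n$ sits on the particles which remain in the horseshoe. The number $a_n$ is defined by
\begin{equation}\label{an}
a_n\int\Theta_n\,\im(X^+-X^-)(t_n,\cdot)\,d\mu=\rho_n^{10+\eta^2}.
\end{equation}
Proposition \ref{amplify} below shows that $0<a_n\le\rho_n^6$.

\step{The map}
Write $\nu^\pm(t)=X^\pm(t)_\#\nu$, and likewise for each part of $\nu$. Take smooth $\chi_n(t)\in[0,1]$, equal to $1$ for $t\le t_n/4$ and to $0$ for $t\ge t_n/2$, with $|\chi_n^{(\alpha)}|\le Ct_n^{-\alpha}$. Define the error
\begin{equation}\label{e}
e_k(t)=c_k\big(\nu_*^++\lambda_1^++\lambda_2^+\big)+\sum_n\chi_n\,c_k(\nu_n^+)-\gamma_k.
\end{equation}
The matrix
\[
\cM_{kj}=\pa_x\pa_yF_k(p_j)=-\pi^{-1}k(k+1)p_j^{-k-2}\qquad(k,j=1,2)
\]
is invertible, since $p_1\ne p_2$. Let $\mathcal P$ be the nearest-point projection in $L^2(0,T)$ onto the ball $\|\Sigma\|_T\le1$. We define $\cT(b^+,b^-,\Sigma)=(\hat b^+,\hat b^-,\hat\Sigma)$ by
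\begin{equation}\label{T}
\hat b^\pm=\cB\nu^\pm-{\bf 1}_{D_0}(e_1+e_2\bar\z),\qquad\hat\Sigma=\mathcal P(\Sigma-\cM^{-1}e).
\end{equation}
A fixed point with $e=0$ gives two solutions of (E), and (K5) forces them to differ.

\section{Lower-order estimates}

The purpose of this section is to prove the following theorem.

\begin{thm}\label{invariance}
For suitable $M,M'$, independent of $\Gamma$, and for $\rho_1$ small enough, $\cT$ is well defined and maps $\cK$ into $\cK$.
\end{thm}

We use repeatedly the inequality
\begin{equation}\label{log}
\ell_k(s)\le CL_n^k(s+\rho_n^{30}).
\end{equation}

\subsection{Particles near $p_0$}

\begin{lem}\label{particles}
The following hold for the trajectories of $b^\pm/m$.

(1) A trajectory which meets $U_n$ during $[0,s_n]$ moves by $o(\rho_n)$ on this interval. One which lies in $U_n$ at time $t_n$ moves by at most $\rho_n^{21/20}$ on $[t_n,s_{n-1}]$.

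(2) A trajectory starting in $|\z|\le2\rho_n$ stays in $|\z|\le CL_n\rho_n$ up to time $s_{n-1}$.

(3) If $l\le n$, $a\in U_l$ and $t\le\min(t_n,s_l)$, then $|(X^+-X^-)(t,a)|\le Ct_n\eps_n/\rho_l$.

(4) If $\Theta_n(a)>0$, then $\big|(X^+-X^-)(s_n,a)-t_n\sigma_n/\rho_n\big|\le t_n\sigma_n/(5\rho_n)$.
\end{lem}
\pf By (K3) and (K4), for $t\le s_{n-1}$ and $\rho_n/2\le|\z|\le r_0$,
\[
|b^\pm/m|\le C\big(|\gamma_1|/\rho_n+|\gamma_2|\big)+CL_n|\z|.
\]
The first term has integral at most $CL_n\rho_{n+1}$ over $[0,s_n]$ and at most $CL_n\rho_n$ over $[s_n,t_n]$. It vanishes on $[t_n,s_{n-1}]$. Since $L_ns_{n-1}=o(\rho_n^{1/20})$, Gronwall's inequality gives (1) and (2).

Let $|\z|,|\z'|\simeq\rho_l$ and $t\le\min(t_n,s_l)$. By (K3) and \eqref{log},
\[
\Big|\frac{b^+}m(\z)-\frac{b^+}m(\z')\Big|\le C\Big(\frac{|\gamma_1|}{\rho_l^2}+\frac{|\gamma_2|}{\rho_l}+L_n\Big)|\z-\z'|+\rho_n^{20},
\]
and the coefficient has time integral $o(1)$. Therefore $\delta=X^+-X^-$ satisfies
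\[
\Big|\delta(t)-\int_0^t\frac{b^+-b^-}m(X^-)\,dt'\Big|\le o(1)\sup_{[0,t]}|\delta|+\rho_n^{20}.
\]
Now (3) follows from (K4). In (4), the point $X^+(s_n,a)$ is within $2\iota\rho_n$ of $i\rho_n$. By (1), both trajectories stay in $U_n$ up to time $s_n$. There $|\rho_n/m-1|\le1/50$, so (K5) gives (4). \ef

\subsection{Amplification}

\begin{prop}\label{amplify}
If $\Theta_n(a)>0$, then $X^\pm(t_n,a)\in U_n$, and at time $t_n$
\begin{equation}\label{cone}
\im(X^+-X^-)\ge c\,|X^+-X^-|\ge\rho_n^{1+\eta^2}.
\end{equation}
Moreover $0<a_n\le\rho_n^6$.
\end{prop}
\pf
\step{One period}
On $[s_n,t_n]$ use the variables $Z=\z/\rho_n$ and $(t-s_n)/\tau_n$. In $|Z-i|\le1/2$, the field $b^+/m$ becomes the field \eqref{model} plus a remainder. By (K3) and \eqref{log}, the remainder is $o(1)$, and its increments are at most $o(1)|Z-Z'|+\rho_n^{20}$. The field $b^-/m$ differs from it by at most $C\tau_n\eps_n\rho_n^{-2}=o(d_n)$.

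Let $\Phi',\Phi''$ be the maps over one given period, each for either field, written in the coordinate $w(Z)$. On $R^1_\pm$ they are within $o(1)$ of $\Phi$. The difference of two trajectories solves a linear equation. Its matrix is within $o(1)$ of the matrix for the two corresponding trajectories of \eqref{model}, and its source is $o(d_n)$. So, for $w,w'$ in the same rectangle $R^1_\pm$, Proposition \ref{horseshoe} gives
\begin{gather}
|\Phi'(w)-S_\pm(w)|\le2\theta,\label{per0}\\
|\Phi'(w)-\Phi''(w')-DS_\pm(w-w')|\le3\theta\max(|w-w'|,d_n/2).\label{per1}
\end{gather}

\step{Growth of the separation}
Let $\Theta_n(a)>0$, and let $\delta=(\delta_1,\delta_2)$ be the difference of the $w$-coordinates of $X^+$ and $X^-$. At time $s_n$, Lemma \ref{particles}(4) gives $|\delta-e^{-i\pi/6}d_n|\le d_n/5$. Hence
\[
|\delta_2|\le\delta_1,\qquad d_n/2\le\delta_1\le|\delta|\le2d_n.
\]
Suppose that at the start of a period $|\delta_2|\le\delta_1$, $\delta_1\ge d_n/2$ and $|\delta|\le\theta$. Since $X^+$ lies in some $R^2_\pm$, both points lie in the same $R^1_\pm$. The error in \eqref{per1} is at most $3\theta|\delta|\le5\theta\delta_1$, so the next difference $\delta'$ satisfies
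\[
\delta_1'\ge2\delta_1,\qquad|\delta_2'|\le\delta_1'/3,\qquad|\delta'|\le\Lambda_1|\delta|.
\]
By the choice of $N_n$, this applies to all $N_n$ periods. At time $t_n$ we have $|\delta|\le\theta$, so both points lie in $U_n$. Also $\delta_1\ge2^{N_n-1}d_n$ and
\begin{equation}\label{sep}
\im(X^+-X^-)=\iota\rho_n\big(\tfrac12\delta_1+\tfrac{\sqrt3}2\delta_2\big)\ge\tfrac15\iota\rho_n\delta_1.
\end{equation}
Together with \eqref{scales}, this proves \eqref{cone}.

\step{The measure of the surviving particles}
At time $s_n$, fix a line $w_2=\hbox{const}\in[-\frac12,\frac12]$. Fix also a sequence of $N_n+1$ signs. By \eqref{per0}, a curve in $R^4_\pm$ joining its vertical sides is mapped to a curve in $|w_2|\le1-4\theta$ whose first coordinate covers $[-1,1]$. The image contains such a curve for each of $R^4_+$ and $R^4_-$. By induction, some point of the line has an $X^+$-orbit which visits the rectangles $R^4_\pm$ with the given signs.

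By \eqref{per1}, an orbit starting within $d_n$ of this point stays within $d_n\Lambda_1^j\le\theta$ of it after $j\le N_n$ periods. So it visits $R^3_\pm$ with the same signs. Different sequences give disjoint intervals of the line. Hence the positions at time $s_n$ whose orbits stay in $R^3_+\cup R^3_-$ have $w$-area at least $2^{N_n}d_n$. By Lemma \ref{particles}(1) they come from initial points in $U_n$, and therefore
\[
\mu\{\Theta_n=1\}\ge c\rho_n^3\,2^{N_n}d_n.
\]
By \eqref{sep} and \eqref{scales}, the integral in \eqref{an} is at least $c\rho_n^{4+\eta^2/2}$. Thus $0<a_n\le\rho_n^6$. \ef

\subsection{Proof of Theorem \ref{invariance}}

We now know that $|\nu|\le C\mu$, with $C$ independent of $M,M',\Gamma$. The mass of $\nu_n$ is at most $C\rho_n^9$.

\step{Conditions (K1)--(K3)}
By Lemmas \ref{pot} and \ref{decomp}, $e$ is bounded, and $\hat b^\pm$ are bounded and log-Lipschitz in space. The constants do not depend on $M,M',\Gamma$. The coefficients of $\hat b^+$ at $p_0$ are
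\[
c_k(\nu^+)-e_k=\gamma_k+\sum_l(1-\chi_l)\,c_k(\nu_l^+).
\]
For $t\le t_n$ only $l\ge n$ contributes, so the sum is $O(\rho_n^6)$. Thus Lemma \ref{decomp} gives (K3), and we fix $M$ large enough for all these bounds.

By \eqref{lip} and Lemma \ref{pot}(2),(3), $\cB\nu^\pm$ has modulus $C(M)\ell_2$ in time. Moreover $|\dot e|\le C(M)$. Indeed, $|\dot X^+|\le CM/r$ is $\mu$-integrable, and by Lemma \ref{particles}(1) the derivative of $\chi_nc_k(\nu_n^+)$ is $O(\rho_n^9\rho_n^{-4})$. This fixes $M'$ and proves (K1). Finally, $\hat b^\pm=\cB\nu_*+o(1)$ on $D_1\cup D_2$, which gives (K2).

\step{Stability of the outer parts}
We claim that, for $t\le t_n$,
\begin{equation}\label{outer}
|\cB(\nu_*^+-\nu_*^-)|+\sum_j|\cB(\lambda_j^+-\lambda_j^-)|+\sum_{l\le n:\ t\le s_l}|\cB(\nu_l^+-\nu_l^-)|=o(\sigma_n).
\end{equation}
On $\supp\nu_*$, (K4) and \eqref{log} give $|X^+-X^-|\le Ct_n\eps_n$. By Lemma \ref{pot}(2), the first term is at most $CL_nt_n\eps_n$. By Lemma \ref{particles}(3), the term with $\nu_l$ is at most $C\rho_l^6L_nt_n\eps_n$.

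For $\lambda_j$, introduce on each of the two trajectories the parameter $q=\int dt/m$. Then
\[
\frac d{dq}(t,\z)=\big(m(\z),\,b^\pm(t,\z)\big),
\]
and the right side has modulus $C\ell_2$ in $(t,\z)$. Since $dx/dq\ge c_0$ and $m\ge c|x-p_j|$, we have $t\ge cq^2$. Compare the trajectories at equal $q$, until the first of them reaches time $t$. By (K4), \eqref{log} and $L_n^2t_n^{1/2}=o(1)$, their positions and their times differ by at most $Ct_n^{1/2}\eps_n$. Then \eqref{lip} gives $d_{p_j}(X^+(t),X^-(t))\le Ct_n^{1/2}\eps_n$. By Lemma \ref{pot}(3), the term with $\lambda_j$ is at most $CL_n^2t_n^{1/2}\eps_n$. Now \eqref{scales} proves \eqref{outer}.

\step{Condition (K4)}
Note that $\hat b^+-\hat b^-=\cB(\nu^+-\nu^-)$. For $t\le t_n$, the measures $\sum_{l\ge n}\nu_l^\pm$ are supported in $|\z|\le CL_n\rho_n$ and have density at most $CL_n\rho_n^7$. Their fields are at most $CL_n^2\rho_n^8=o(\eps_n)$. All other parts are covered by \eqref{outer}.

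\step{Condition (K5)}
Let $\z\in U_n$ and $t\le s_n$. By \eqref{outer}, only the parts $\nu_l$ with $l>n$ matter. They are supported in $|\z'|\le CL_n\rho_{n+1}$, so \eqref{BS} gives
\[
|\cB\nu_l^\pm(\z)|\le CL_n\rho_l^9\rho_{n+1}\rho_n^{-2}.
\]
The sum over $l\ge n+2$ is at most $CL_n\rho_{n+1}^{9\eta-\eta^2}\sigma_n=o(\sigma_n)$. For $l=n+1$ the bound is $CL_n\rho_{n+1}^{-\eta^2}\sigma_n$. Since $t_{n+1}=\rho_n^{\eta/10}t_n$, the interval $[0,t_{n+1}]$ contributes $o(t_n\sigma_n)$ to (K5).

Let now $t_{n+1}\le t\le s_n$ and $\Theta_{n+1}(a)>0$. By \eqref{cone} and Lemma \ref{particles}(1), the difference $X^+-X^-$ has changed by a relative amount $o(1)$ since time $t_{n+1}$. For $|\z'|\le2\rho_{n+1}$ we have $\na_{\z'}K=(\pi\z^2)^{-1}\big((0,1)+o(1)\big)$. Using \eqref{cone} again,
\[
K(\z,X^+(t))-K(\z,X^-(t))=\frac{1+o(1)}{\pi\z^2}\,\im(X^+-X^-)(t_{n+1}).
\]
Integrating against $\nu_{n+1}$ and using \eqref{an}, we obtain
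\[
\overline{\cB(\nu_{n+1}^+-\nu_{n+1}^-)(\z)}=(i\rho_n/\z)^2\,\sigma_n\,(1+o(1)).
\]
On $U_n$ we have $|(i\rho_n/\z)^2-1|\le1/40$. This proves (K5), and the proof of Theorem \ref{invariance} is complete. \ef

\section{Higher-order time-derivative estimates}

In this section $(b^+,b^-,\Sigma)$ is a fixed point of $\cT$, and we drop the superscript $+$. The vorticity is now transported by the field which it generates, up to the correction in \eqref{T}. This gives the additional regularity needed for the following result.

\begin{thm}\label{vanish}
If $\Gamma$ is large and $\rho_1$ is small enough, then $e=0$ at every fixed point of $\cT$.
\end{thm}

\subsection{Material derivatives of the velocity}

Lemma \ref{decomp} gives $|\im b|\le Cr$ on $D$. For $j=1,2$, \eqref{linear} gives $c_1(\nu(t),p_j)=m_j(p_j)+o(1)$ and $c_2(\nu(t),p_j)=o(1)$. Indeed, $\nu_*$ moves by $O(T)$, and the other parts contribute $O(H)$. Hence
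\begin{equation}\label{near}
b=m_j(p_j)+o(1),\qquad\im b=o(r)\qquad\hbox{for}\ |\z-p_j|\le CH.
\end{equation}

\begin{prop}\label{material}
Let $X(t)$ be a trajectory which stays off the real axis. Put $B(t)=b(t,X(t))$ and $r=r(X(t))$. Then $B\in W^{2,\infty}(0,T)$ and
\[
|\dot B|\le Cr^{-1},\qquad|\ddot B|\le Cr^{-3}.
\]
For the particles of $\lambda_1,\lambda_2$, the constant $C$ can be replaced by $o(1)$.
\end{prop}
\pf Let $v=b/m$, and extend fields to the mirror image of $D$ by $v(\bar\z)=\overline{v(\z)}$. We write $g\in\mathcal C^\beta_a$ if, uniformly in $t$,
\[
|g(\z)|\le Cr^a,\qquad|g(\z)-g(\z')|\le Cr^a(|\z-\z'|/r)^\beta\quad\hbox{for}\ |\z-\z'|\le r/2,
\]
where $r=r(\z)$. By (K1), $v\in\mathcal C^{3/4}_{-1}$. In this proof, a prime on a field denotes its value at $\z'$.

The density of $|\tilde\nu(t)|$ is at most $Cr'$. We call $|\z'-\z|\le r/2$ the near zone and its complement the far zone. In the far zone, $|\z'-\z|\ge c(r+r')$. Thus
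\[
J_0(\z)=\int_{\rm far}\frac{d\tilde\nu(t)}{(\z'-\z)^2}
\]
is bounded. At the particles of $\lambda_j$ it is $o(1)$. Indeed, the parts other than $\nu_*$ contribute $O(H)$, and the contribution of $\nu_*$ tends to a multiple of $c_2(\nu_*,p_j)=0$.

\step{The first derivative}
Write \eqref{BS} as an integral over the initial positions. The derivative of the kernel along two trajectories leads to
\[
J_1(\z)=\int\frac{v-v'}{(\z'-\z)^2}\,d\tilde\nu(t).
\]
The near zone contributes $O(1)$. The far zone contributes $vJ_0$ plus a term bounded by $C\int(r+r')^{-2}$. Hence
\begin{equation}\label{J1}
J_1=vJ_0+O\big(\log(e+1/r)\big).
\end{equation}
To compare $J_1$ at two points at distance $d\le r/8$, split the near zone at $|\z'-\z|=2d$. The two pieces contribute at most $C(d/r)^{3/4}\log(r/d)$, and the far zone at most $Cr^{-1}(d/r)^{3/4}$. So $J_1\in\mathcal C^{1/2}_{-1}$.

These integrals converge absolutely, uniformly in time along $X$, and distinct trajectories do not meet. So Fubini's theorem justifies the differentiation. Since $e$ is Lipschitz, \eqref{T} shows that $\dot B=b_1(t,X)$ for a field $b_1\in\mathcal C^{1/2}_{-1}$. Therefore $\ddot X=\mathfrak a(t,X)$, where
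\begin{equation}\label{acc}
\mathfrak a=\frac{b_1}m-\frac{(b\cdot\na m)\,b}{m^3}\in\mathcal C^{1/2}_{-3},\qquad|\im\mathfrak a|\le Cr^{-2}.
\end{equation}

\step{The bound for $\ddot e$}
Near $p_1,p_2$ the function $F_k$ is smooth, and $\pa_xF_k=O(y)$. By \eqref{acc}, $\frac{d^2}{dt^2}F_k(X)=O(r^{-2})$ on $D\setminus D_0$, and this is $\mu$-integrable. The second derivative of $\chi_nc_k(\nu_n)$ is $O(\rho_n^9\rho_n^{-6})$. Thus $|\ddot e|\le C$.

\step{The second derivative}
Differentiating the kernel once more leads to
\[
J_2(\z)=\int\Big[\frac{2(v-v')^2}{(\z'-\z)^3}+\frac{\mathfrak a-\mathfrak a'}{(\z'-\z)^2}\Big]d\tilde\nu(t),
\]
where each point $\z'$ is taken together with its mirror image. By the H\"older bounds, the near zone contributes $O(r^{-2})$. In the far zone, the first term contributes at most
\[
C\int(r^{-2}+r'^{-2})(r+r')^{-3}r'\le Cr^{-2}\log(e+1/r).
\]
The term with $\mathfrak a$ gives $\mathfrak aJ_0$. The term with $\mathfrak a'$ gives $O(r^{-2})$ on $r'\ge r/2$. On $r'<r/2$ we use the oddness of $\tilde\nu$ and \eqref{acc}:
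\[
\Big|\frac{\mathfrak a'}{(\z'-\z)^2}-\frac{\overline{\mathfrak a'}}{(\bar\z'-\z)^2}\Big|\le C\frac{|\im\mathfrak a'|}{r^2}+C\frac{r'|\mathfrak a'|}{r^3}\le\frac C{r'^2r^2}.
\]
The integral of this against $r'dx'dy'$ is $O(r^{-1})$. Hence
\begin{equation}\label{J2}
J_2=\mathfrak aJ_0+O\big(r^{-2}\log(e+1/r)\big),
\end{equation}
and Fubini's theorem applies as before. The correction in \eqref{T} has second derivative $O(r^{-3})$ along $X$. This proves the bound for $\ddot B$.

For the particles of $\lambda_j$ the correction is absent, $J_0=o(1)$ and $r=o(1)$. So the last assertion follows from \eqref{J1} and \eqref{J2}. \ef

\subsection{The singular coefficients}

\begin{lem}\label{signal}
For $j,k=1,2$ one has
\[
\big\|c_k(\lambda_j(t))-\cM_{kj}\Sigma_j\big\|_T\le C\Gamma^{-2}+o(1),
\]
with $C$ independent of $\Gamma$.
\end{lem}
\pf By definition, $c_k(\lambda_j(t))=\iint F_k(Y(t;s,h))W_j\,dsdh$. Write $Y=p_j+x+iy$. We compare $x+iy$ with
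\[
Y_0=x_0+ih,\qquad x_0=h\,\xi\big((t-s)/h^2\big).
\]

\step{The model integral}
We have $\pa_s^2(hx_0)=\kappa_{h^2}(t-s)$. Two integrations by parts and Lemma \ref{calderon} give
\begin{equation}\label{modelint}
\iint hx_0\,W_j\,dsdh=\Sigma_j-P_{H^2}*\Sigma_j.
\end{equation}
Since $\|\Sigma_j\|_{L^1}\le CT^{7/2}$, the derivative of order $\alpha\le3$ of the last term is at most $C\Gamma^{-2}T^{5/2-\alpha}$. Its norm is therefore at most $C\Gamma^{-2}$.

\step{Comparison of the trajectories}
By \eqref{near}, $dy/dx=o(r)$. Hence $y=h+o(r^2)$ and $dt/dx=(1+o(1))(x^2+h^2)^{1/2}$. It follows that $x=(1+o(1))x_0$, so that
\begin{equation}\label{YY}
|Y-p_j-Y_0|=o(r),\qquad r^2\simeq h^2+|t-s|.
\end{equation}
Write $\dot Y=(1+\varepsilon)/r$ with $\varepsilon=B/m_j(Y)-1$. By \eqref{near} and Proposition \ref{material}, on $[0,T]$,
\begin{equation}\label{veps}
\varepsilon^{(\alpha)}=o(r^{-2\alpha}),\qquad\im\varepsilon^{(\alpha)}=o(r^{1-2\alpha})\qquad(\alpha=0,1,2).
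\end{equation}
Consider $G=F_k(Y)-\pa_yF_k(p_j)\,h-\cM_{kj}\,hx_0$. We claim that
\begin{equation}\label{G}
|\pa_t^\alpha G|\le o(1)\,(h^2+|t-s|)^{1-\alpha}\qquad(\alpha=0,1,2,3).
\end{equation}
Since $F_k$ is odd in $y$, we have $F_k(Y)=\pa_yF_k(p_j)y+\cM_{kj}xy+O(r^3)$. This gives the case $\alpha=0$. Next,
\[
\pa_tF_k(Y)=\frac{\pa_xF_k}r(1+\re\varepsilon)+\frac{\pa_yF_k}r\im\varepsilon.
\]
The smooth function $\pa_xF_k-\cM_{kj}y$ vanishes to second order at $p_j$. Let $\Xi(\z)=\im\z/|\z|$. By \eqref{veps}, $\pa_tF_k(Y)$ equals $\cM_{kj}\Xi(Y-p_j)$ up to a term whose derivatives of order $\alpha\le2$ are $o(r^{-2\alpha})$. On the other hand, $\pa_t(hx_0)=\Xi(Y_0)$.

With $V=|\z|^{-1}\pa_x$, the function $V^\alpha\Xi$ is smooth away from $0$ and homogeneous of degree $-2\alpha$. So \eqref{veps} and \eqref{YY} give, for $\alpha\le2$,
\[
\pa_t^\alpha\,\Xi(Y-p_j)=(V^\alpha\Xi)(Y-p_j)+o(r^{-2\alpha})=\pa_t^\alpha\,\Xi(Y_0)+o(r^{-2\alpha}).
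\]
This proves \eqref{G}.

\step{Integration}
Integrate \eqref{G} against $|W_j|\le C$ over $|s|\le CH^2$, $0<h\le H$. For $\alpha\le2$ we obtain $o(H^{5-2\alpha})=o(T^{5/2-\alpha})$. For the increment of the second derivative over a time $d$, use $\alpha=2$ where $h^2+|t-s|\le2d$, and $\alpha=3$ elsewhere. Both regions contribute $o(1)d^{1/2}$. Hence $\|\iint GW_j\|_T=o(1)$. Since $\int W_j\,ds=0$, the lemma follows from \eqref{modelint}. \ef

\begin{lem}\label{rest}
The functions $c_k(\nu_*(t))$, $\sum_n\chi_nc_k(\nu_n(t))$ and $\gamma_k$ are $o(1)$ in the norm $\|\cdot\|_T$.
\end{lem}
\pf For $\gamma_k$, use $|\gamma_k^{(\alpha)}|\le CT^{8-2\alpha}$. Proposition \ref{material} gives $|X^{(\alpha)}|\le Cr^{1-2\alpha}$ for $1\le\alpha\le3$. On the support of $\chi_n$, the particles of $\nu_n$ have $r\simeq\rho_n$. So the derivatives of $\chi_nc_k(\nu_n)$ up to order three are $O(\rho_n^9\rho_n^{-8})$. Their sum is $O(\rho_1)=O(T^{10})$.

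The function $f(t)=c_k(\nu_*(t))$ has bounded third derivative, and $f(0)=0$. At time zero, the other parts of $\nu$ change $b$ by $O(H^4)$ in $C^1(D_*)$, since $|K|\le Cy'$. They change $J_1$ on $D_*$ by at most
\[
CH^4+C\int r^{-1}d|\nu-\nu_*|=O(H^2).
\]
Without these parts, $\dot f(0)$ and $\ddot f(0)$ would be components of $I_1[\om_*]$ and $I_2[\om_*]$, which vanish. Hence $\dot f(0)=O(T^2)$ and $\ddot f(0)=O(T)$. It follows that $\|f\|_T=O(T^{1/2})$. \ef

\subsection{Proof of Theorem \ref{vanish}}

By \eqref{e} and Lemmas \ref{signal} and \ref{rest},
\[
\|\Sigma-\cM^{-1}e\|_T\le C\Gamma^{-2}+o(1).
\]
Fix $\Gamma$ so that $C\Gamma^{-2}\le1/2$, and then take $\rho_1$ small. Then $\Sigma-\cM^{-1}e$ lies in the unit ball, where $\mathcal P$ is the identity. The fixed point equation becomes $\Sigma=\Sigma-\cM^{-1}e$, so $e=0$. \ef

\section{Non-uniqueness for system (E)}

We can now state a more precise form of Theorem \ref{main}.

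\begin{thm}\label{precise}
For $\rho_1$ small enough there are $\om_0\in L^\infty(\Om)$ and two Yudovich solutions $\om^\pm$ on $[0,T]$ with initial vorticity $\om_0$, whose fields $b^\pm$ in \eqref{ode} satisfy {\rm(K1)--(K5)}. Each $\om^\pm$ is obtained by transporting $\om_0$ along an area-preserving flow of $u^\pm$, defined almost everywhere on $\{\om_0\neq0\}$, whose trajectories stay in $\Om$. Moreover, $\|u^\pm(t)\|_{L^2(\Om)}$ is constant.
\end{thm}

\subsection{Existence of a fixed point}

\begin{prop}\label{fixed}
The map $\cT:\cK\to\cK$ is continuous and has a fixed point.
\end{prop}
\pf Consider a convergent sequence in $\cK$. By Lemma \ref{flow}, almost every trajectory of $X^\pm$ converges uniformly in time. For the same reason, $Y(0;s,h)$ and the two trajectories starting from it converge for each $(s,h)$. The functions $W_j$ and $\Theta_n$ converge almost everywhere and boundedly. The numbers $a_n$ converge, by the lower bound in the proof of Proposition \ref{amplify}.

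Since the masses of the $\nu_n$ are uniformly summable, $\nu^\pm(t)$ and all its parts converge weakly for each $t$. They are bounded by $C\mu$, and the kernels $K,F_k$ are $\mu$-integrable on $D$. Hence $e$ and $\hat b^\pm$ converge pointwise and boundedly. By (K1), $\hat b^\pm$ converge uniformly. Since $\mathcal P$ is continuous in $L^2$, $\hat\Sigma$ converges in $L^2$, and so in $C^2$ by compactness. Schauder's theorem now gives a fixed point. \ef

\subsection{Going back to (E)}

\noindent{\bf Proof of Theorems \ref{precise} and \ref{main}.}
Take a fixed point from Proposition \ref{fixed}. By Theorem \ref{vanish} we have $e=0$. So \eqref{T} becomes
\[
b^\pm(t)=\cB\big(X^\pm(t)_\#\nu\big)\qquad\hbox{on}\ D,
\]
with the same measure $\nu$ for both signs. Define $\om_0$ and $\om^\pm$ by
\[
\nu=(\om_0\circ\Psi)\mu,\qquad\nu^\pm(t)=(\om^\pm(t)\circ\Psi)\mu.
\]
These functions are bounded. Let $u^\pm$ be given by \eqref{E2}. By \eqref{ode} and Lemma \ref{flow}, $\Psi\circ X^\pm\circ\Psi^{-1}$ is an area-preserving flow of $u^\pm$. It stays in $\Om$ and carries $\om_0$ to $\om^\pm(t)$. Differentiating a test function along this flow and integrating against $\om_0$, we obtain \eqref{weak}.

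Since $u^\pm\om^\pm\in L^\infty(0,T;L^2)$, each $\om^\pm$ is Lipschitz in time with values in $H^{-1}(\Om)$. Therefore
\[
\frac12\frac d{dt}\|u^\pm\|^2_{L^2}=\int_\Om\om^\pm\,u^\pm\cdot\na\psi^\pm=0.
\]

Finally, suppose that the two solutions coincide on $[0,t]$ for some $t>0$. Choose $n$ with $s_n\le t$. Then the left side of (K5) equals $s_n\sigma_n$, which is larger than $t_n\sigma_n/10$. This contradiction completes the proof. \ef

\end{document}
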